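\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,tikz}
\usetikzlibrary{arrows}

\title{Tilings of Closed Surfaces by Congruent Convex Polygons: Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
No algorithm decides whether congruent copies of a given convex hyperbolic polygon tile some closed surface. This remains true for polygons with rational angles and at most eight side lengths that tile the hyperbolic plane and carry an invariant random tiling.
\end{abstract}

\section{Introduction}

The edge-to-edge tilings of the sphere by congruent polygons are completely known. Akama, Wang and Yan \cite{awy} found the eight tilings by equilateral pentagons, and the other polygons are treated in \cite{cly1,cly2,wy1,wy2}. The convex tiles of flat tori are given by Rao's computer assisted classification \cite{rao}. Li, Wang, Wu and Yan \cite{lwwy1,lwwy2} have started on the hyperbolic surfaces, and observed that the edge-to-edge problem is finite once the surface is fixed and the polygon has at least seven sides. In this paper, we let the surface vary, and ask which convex polygons tile at least one closed surface. We show that the question has no effective answer.

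\begin{theorem*}
There is an algorithm that assigns to every Turing machine $M$ a convex hyperbolic polygon $P_M$ with the following properties.
\begin{enumerate}
\item The angles of $P_M$ are rational multiples of $\pi$. The sides have at most eight different lengths, and the exponentials of the lengths are algebraic numbers.
\item $P_M$ tiles a closed surface if and only if $M$ halts on the blank tape. If $M$ halts after $T$ steps, then every such tiling has more than $17^T$ tiles.
\item For every $M$, the polygon $P_M$ tiles the hyperbolic plane, and the space of these tilings has a probability measure invariant under all isometries.
\end{enumerate}
\end{theorem*}

A {\em tiling of a closed surface} by $P$ is the quotient of a tiling of ${\mathbb H}^2$ by congruent copies of $P$, by a group of symmetries that acts freely and with compact quotient. Reflected copies are allowed, and the tiling is not assumed to be edge-to-edge. A tile may touch itself in the quotient, and the surface may be non-orientable. Both features disappear in a suitable finite cover. By Selberg's lemma, $P$ tiles a closed surface exactly when it has a {\em strongly periodic} tiling of ${\mathbb H}^2$, i.e., one with cocompact symmetry group.

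The first part of the theorem says that $P_M$ has an exact finite description. The third part says that the difficulty lies entirely in closing up the surface, since all our polygons tile the plane.

We call a convex polygon {\em nearly right} if its angles lie strictly between $\frac{2}{5}\pi$ and $\frac{2}{3}\pi$, and no two of them (equal or not) add up to $\pi$. The polygons $P_M$ are nearly right.

\begin{corollary*}
\begin{enumerate}
\item It is undecidable whether a given convex hyperbolic polygon tiles a closed surface.
\item For each $n$, there is a least number $G(n)$ such that any nearly right $n$-gon that tiles a closed surface also tiles an orientable one of genus $\le G(n)$. No computable function is an upper bound for $G$.
\item There is a convex polygon that has an isometry invariant random tiling of ${\mathbb H}^2$, but no strongly periodic tiling.
\end{enumerate}
\end{corollary*}

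The earlier undecidability results in dimension two that we know of use several tiles. In the Euclidean plane, Berger \cite{berger} treated the existence of tilings, and Gurevich and Koryakov \cite{gk} the existence of periodic tilings. Demaine and Langerman \cite{dl} and Stade \cite{stade} reduced the number of tiles in Berger's theorem to three and two, and D\v{z}uklevski \cite{dz} obtained sets of convex tiles. In the hyperbolic plane, Robinson \cite{robinson} treated tilings containing a prescribed tile, and Kari \cite{kari} and Margenstern \cite{marg1} the general problem. Margenstern \cite{marg2} also treated tilings invariant under one translation, which is a weaker requirement than tiling a closed surface.

For a single convex hyperbolic polygon, the closest work is due to Maiti \cite{maiti}, who showed that the Heesch numbers are unbounded. Margulis and Mozes \cite{mm} and Maiti \cite{maiti} found convex polygons that tile ${\mathbb H}^2$ but no closed surface, by area and counting arguments. An invariant measure, in the sense used by Bowen and Radin \cite{br}, gives a consistent frequency to every local pattern. Therefore the example in the third part of the corollary is not explained by such a count.

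We now describe the proof. The classification in \cite{awy} starts from the {\em anglewise vertex combination}, the list of the collections of angles that can meet at a vertex. We go in the opposite direction, and design the angles to get a prescribed list. In Section \ref{angle}, we show that any rule on quadruples of labels can be enforced by angle sums, with one deliberate exception: the angles come in orbits of size four, and each orbit also fills a vertex. In Section \ref{rule}, we write down a rule that runs $M$ along concentric rows of tiles. In Section \ref{polygon}, we arrange all the needed pieces of boundary around one polygon.

The main difficulty is that most tiles of a hyperbolic disk lie in its last row. Their free sides must be glued to each other after the machine halts, and yet such gluing alone must never give a tiling. The orbits provide the gluing. Eight special corners of the polygon, the {\em feet}, cannot take part in it, and force a computation to be present. This is carried out in Section \ref{tiling}.

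Three ingredients are borrowed. Letting the rotation of one many-sided tile select one of many roles is an idea from \cite{one,dl}. Running a machine along rows that grow from a seed goes back to \cite{robinson}. The final gluing of four copies is modelled on the usual way of closing up a right-angled polygon.

The number of sides of $P_M$ is very large and depends on $M$, and the polygon is not equilateral. We make no claim about a fixed number of sides, or about equilateral polygons.

Throughout the paper, {\em side} and {\em corner} refer to a polygon, and {\em edge} and {\em vertex} refer to a tiling.

\section{Angle Combination at Degree $4$ Vertex}
\label{angle}

Let $\Lambda$ be a finite set of {\em labels}. Let $R\subset\Lambda^4$ be invariant under permutations, such that every label appears in some member of $R$. We first represent the labels by vectors, so that a vanishing sum of four vectors detects $R$.

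Let $\omega=e^{2\pi i/3}$ and $I=R\times\{1,2,3\}$, and let $e_\iota$, $\iota\in I$, be the standard basis of ${\mathbb Z}[\omega]^I$. For $\iota=((x_0,x_1,x_2,x_3),j)$ and $a\in\{1,2,3\}$, we call $u=\omega^ae_\iota$ a {\em pointer}, and put
\[
\lambda(u)=x_a,\qquad \mu(u)=x_0.
\]
A vector $v\in{\mathbb Z}[\omega]^I$ is a {\em code} if there are pointers $u,u'$ on different coordinates, with $\lambda(u')=\mu(u)$, such that the entries of
\[
v-90u+30u'
\]
have absolute value $\le 6$ at the coordinate of $u$, $\le 4$ at the coordinate of $u'$, and $\le 13$ elsewhere. We say $v$ is {\em large} at the first coordinate and {\em medium} at the second. A large entry has absolute value $\ge 84$, and a medium entry has absolute value between $26$ and $34$. Hence $v$ determines $u$ and $u'$, and we define the label $\lambda(v)=\lambda(u)$.

There are finitely many codes. Every label is the label of a code of the form $90u-30u'$, by the assumptions on $R$. No code is zero. Moreover, no two codes add up to zero: at the large coordinate of one of them, the sum has absolute value at least $\min\{90-12,\,84-34\}$.

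Suppose $v$ is a code with pointers $u,u'$, and $(\lambda(v),x_1,x_2,x_3)\in R$. We choose $j$ such that $v$ is neither large nor medium at $\iota=((\lambda(v),x_1,x_2,x_3),j)$. By rounding the two integer components of each entry, we write $-v=y_1+y_2+y_3$ in ${\mathbb Z}[\omega]^I$, such that all entries of $y_a+\frac{1}{3}v$ have absolute value $\le\frac{4}{3}$. Let
\begin{equation}\label{extend}
v_a=90\omega^ae_\iota+y_a,\qquad a=1,2,3.
\end{equation}
Then $v+v_1+v_2+v_3=0$. By
\[
\tfrac{13}{3}+\tfrac{4}{3}\le 6,\qquad
\tfrac{6}{3}+\tfrac{4}{3}\le 4,\qquad
\tfrac{34}{3}+\tfrac{4}{3}\le 13,
\]
the vector $v_a$ is a code with pointers $\omega^ae_\iota,u$, and with label $x_a$.

Conversely, suppose four codes add up to zero. We consider a coordinate at which exactly $k\ge 1$ of them are large. We will use the fact that a nonzero element of ${\mathbb Z}[\omega]$ has absolute value $\ge 1$.

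\subsubsection*{Case. $k=2$ or $4$}

A sum of two or four cube roots of unity is nonzero. Hence the sum of the four entries has absolute value at least $90-12-68$ or $90-24$. Both are positive, a contradiction.

\subsubsection*{Case. $k=3$}

By $90-18-34>0$, the three cube roots of unity add up to zero. Therefore the three pointers are $\omega e_\iota,\omega^2e_\iota,\omega^3e_\iota$.

\subsubsection*{Case. $k=1$}

By $84>34+34+13$, the other three codes are all medium at the coordinate. Let $u$ be the pointer of the large entry, and $u_1',u_2',u_3'$ be the pointers of the medium entries. The entry of $90u-30(u_1'+u_2'+u_3')$ lies in $30{\mathbb Z}[\omega]$, and has absolute value $\le 6+12$. Hence it is zero, and $u_1'=u_2'=u_3'=u$.

\medskip

A code is medium at only one coordinate. Therefore the four large coordinates cannot be all different. It follows that three codes are large at one coordinate $((x_0,x_1,x_2,x_3),j)$, and the fourth is large at another. The first three have labels $x_1,x_2,x_3$ by the case $k=3$. The fourth has label $\lambda(u)=\lambda(u_1')=x_0$ by the case $k=1$. We conclude that the four labels form a member of $R$.

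Next we introduce the orbits. Let ${\mathcal A}$ be the set of pairs $(v,h)$, where $v$ is a code and $h\in{\mathbb Z}/4$. Let $\lambda(v,h)=\lambda(v)$ and $\sigma(v,h)=(v,h+1)$. We take $t_0,t_1,t_2,t_3\in{\mathbb Z}^3$ whose only linear relation is $t_0+t_1+t_2+t_3=0$, and give $(v,h)$ the weight $v\otimes t_h$ in the free abelian group ${\mathbb Z}[\omega]^I\otimes_{\mathbb Z}{\mathbb Z}^3$.

Given at most four elements of ${\mathcal A}$, let $V_h$ be the sum of the codes of those with second coordinate $h$. The weights add up to zero exactly when $V_0=V_1=V_2=V_3$. If the common value is nonzero, then there is one element for each $h$, and the four elements form an orbit of $\sigma$. If the common value is zero, then no $h$ is used exactly once or twice. For two elements this is impossible. For four elements, it means that they have the same $h$, and their codes add up to zero.

Finally, we choose a homomorphism from the group of weights to ${\mathbb Z}$ that kills no nonzero sum of at most four weights. We denote by $\phi(\alpha)$ the image of the weight of $\alpha\in{\mathcal A}$. Together with \eqref{extend}, this proves the following.

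\begin{lemma}\label{coding}
From $\Lambda$ and $R$, one can compute a finite set ${\mathcal A}$, a permutation $\sigma$ of ${\mathcal A}$ with all orbits of size four, a surjection $\lambda\colon{\mathcal A}\to\Lambda$ constant on the orbits, and a map $\phi\colon{\mathcal A}\to{\mathbb Z}$, with the following properties.
\begin{enumerate}
\item $\phi(\alpha)+\phi(\beta)\ne 0$ for all $\alpha,\beta\in{\mathcal A}$.
\item The sum of $\phi$ over an orbit is zero. Any other quadruple with sum zero has its labels in $R$, and its image under $\sigma$ again has sum zero.
\item If $(\lambda(\alpha),x_1,x_2,x_3)\in R$, then there are $\alpha_1,\alpha_2,\alpha_3\in{\mathcal A}$ with labels $x_1,x_2,x_3$, such that $\phi(\alpha)+\phi(\alpha_1)+\phi(\alpha_2)+\phi(\alpha_3)=0$.
\end{enumerate}
\end{lemma}

\section{Vertex Rule for a Turing Machine}
\label{rule}

We define $\Lambda$ and $R$ from the machine $M$.

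By standard modifications, which do not shorten the computation, we may assume that the tape is infinite only to the right, the head starts in the first cell and does not move in the first step, and the machine can halt only after at least one step, on a blank first cell, in one special state. After halting, the configuration stays unchanged.

Let $\Sigma$ consist of the tape symbols, the pairs of a machine state and a tape symbol, and a separator $\#$. Let $C_t$ be the word describing the first $t+1$ cells at time $t$. Then $C_0$ is a single letter $a_0$, and there is a letter $\Diamond$ such that $C_t$ begins with $\Diamond$ exactly when the machine has halted by time $t$.

For consecutive letters $l,a,r$, let $F_1(l,a,r)$ be the letter that replaces $a$ after one step, with $F_1(l,\#,r)=\#$. Let $F_2(l,a,r)$ be the blank tape symbol if $a\ne\#$ and $r=\#$, and be the empty word $\varnothing$ otherwise. If we replace every letter $a$ of a cyclic word by $F_1(l,a,r)F_2(l,a,r)$, then for any $n\ge 1$, we get
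\begin{equation}\label{step}
(\#C_t)^n\longmapsto(\#C_{t+1})^n.
\end{equation}

\subsubsection*{States}

A {\em state} is either the {\em source state} $\star$, or consists of the following:
\begin{itemize}
\item a {\em mode}, which is {\em run}, {\em halt} or {\em collar};
\item a {\em role}, which is {\em first}, {\em middle} or {\em last};
\item a {\em letter} $a\in\Sigma\cup\{\varnothing\}$, and two {\em signals} $l,r\in\Sigma$.
\end{itemize}
We only allow the states that satisfy
\begin{equation}\label{halt}
\text{mode}=\text{halt},\; a=\#\quad\Longrightarrow\quad r=\Diamond.
\end{equation}

We write $p\,|\,q$ if $p,q\ne\star$ have the same mode, and
\[
l(q)=\begin{cases} a(p), & a(p)\ne\varnothing,\\ l(p), & a(p)=\varnothing,\end{cases}
\qquad
r(p)=\begin{cases} a(q), & a(q)\ne\varnothing,\\ r(q), & a(q)=\varnothing.\end{cases}
\]
Consider a cyclic sequence of states related in this way, with at least one nonempty letter. Then the signals of each state are the nearest nonempty letters strictly to its left and right.

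We write $p\to q$ if $q\ne\star$, and one of the following holds.
\begin{itemize}
\item $p=\star$, and $q$ has mode run.
\item The modes of $(p,q)$ are (run, run), (run, halt) or (halt, collar). Moreover, if $a(p)\ne\varnothing$ and $q$ is first or last, then $a(q)$ is respectively $F_1$ or $F_2$ of $(l(p),a(p),r(p))$. In all other cases, $a(q)=\varnothing$.
\end{itemize}

The {\em symbols} are $V(p,q)$ for $p\,|\,q$, and $H(p,q,j)$ for $p\to q$ and $0\le j\le 8$. We call $j$ the {\em counter}. We number the symbols by $1,2,\dots,N$, and put $m=2N+1$.

\subsubsection*{Labels}

Each side of our polygon will have a {\em class} in $\{1,\dots,6\}$, a {\em colour} in ${\mathbb Z}/m$, and an {\em arrow} pointing to one of its two ends. The classes $1,2,3,4$ are {\em ordinary}. Adjacent sides have different classes.

The {\em label} of a corner is the unordered pair of the data of its two sides, where an arrow is recorded as pointing into or out of the corner. Let $\Lambda$ be the set of all such labels. A corner whose sides have classes $5$ and $6$ is a {\em foot}.

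Suppose two sides are glued along an edge. If their colours are equal, then the edge is {\em blank}. Otherwise, for exactly one of the two sides, its colour minus the other colour is the number of a symbol. We say this side is {\em leading}, and the edge {\em carries} the symbol. We direct the edge by the arrow of the leading side.

\subsubsection*{Three types of vertices}

The rule $R$ consists of the quadruples of labels that can be arranged around a vertex, such that glued sides have the same class, the four edges have four different classes, and the vertex has one of the three types in Table \ref{types} and Figure \ref{typefig}. In the table, $XY$ is the edge between the corners $X$ and $Y$, with the leading side belonging to $X$. The words ``in'' and ``out'' give the direction of the edge at the vertex.

\begin{table}[htp]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|l|}
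\hline
Type & Corners & Edges \\
\hline\hline
I & $O,E,K,E'$ & $EO\colon H(p,q_1,j)$, in; \quad $EK\colon V(q_1,q_2)$, in; \\
 & & $KE'\colon V(q_2,q_3)$, in; \quad $E'O\colon H(p,q_3,j')$, out. \\
\hline
II & $A,E,E',A'$ & $EA\colon H(p,q,8)$, in; \quad $EE'\colon V(q,q')$, in; \\
 & & $E'A'\colon H(p',q',0)$, out; \quad $AA'\colon V(p,p')$, out. \\
\hline
III & $A,A',U,F$ & $AA'\colon V(p,p')$, out; \quad the other three are blank. \\
\hline
\end{tabular}
\caption{Three types of vertices. The corners are listed in cyclic order.}
\label{types}
\end{table}

\begin{figure}[htp]
\centering
\begin{tikzpicture}[>=latex]

\draw (-1.5,0) -- (1.5,0) (-0.8,-1.2) -- (0,0) -- (0.8,-1.2);
\draw[->] (-1.5,0) -- (-0.8,0);
\draw[->] (0,0) -- (1.1,0);
\draw[->] (-0.8,-1.2) -- (-0.4,-0.6);
\draw[->] (0.8,-1.2) -- (0.4,-0.6);
\node at (0,0.5) {$O$};
\node at (-1,-0.5) {$E$};
\node at (0,-0.9) {$K$};
\node at (1,-0.5) {$E'$};
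\node at (0,-1.7) {I};

\begin{scope}[xshift=4.2cm]
\draw (-1.5,0) -- (1.5,0) (0,-1.2) -- (0,1.2);
\draw[->] (-1.5,0) -- (-0.8,0);
\draw[->] (0,0) -- (1.1,0);
\draw[->] (0,-1.2) -- (0,-0.5);
\draw[->] (0,0) -- (0,0.8);
\node at (-0.6,0.5) {$A$};
\node at (0.6,0.5) {$A'$};
\node at (-0.6,-0.5) {$E$};
\node at (0.6,-0.5) {$E'$};
\node at (0,-1.7) {II};
\end{scope}

\begin{scope}[xshift=8.4cm]
\draw[dashed] (-1.5,0) -- (1.5,0) (0,-1.2) -- (0,0);
\draw (0,0) -- (0,1.2);
\draw[->] (0,0) -- (0,0.8);
\node at (-0.6,0.5) {$A$};
\node at (0.6,0.5) {$A'$};
\node at (-0.6,-0.5) {$F$};
\node at (0.6,-0.5) {$U$};
\node at (0,-1.7) {III};
\end{scope}

\end{tikzpicture}
\caption{$H$-edges point right, $V$-edges point up, and blank edges are dashed.}
\label{typefig}
\end{figure}

We impose the following further conditions.
\begin{description}
\item[Type I.] We have $p\to q_2$. The state $q_1$ is not last, $q_2$ is middle, and $q_3$ is not first. If $p=\star$, then the letters of $q_1,q_2,q_3$ are $\#,a_0,\#$. If $p\ne\star$, then $j'=j+1$ when $O$ is a foot, and $j'=j$ otherwise.
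\item[Type II.] The state $q$ is last, and $q'$ is first.
\item[Type III.] The states $p,p'$ have mode collar.
\end{description}

The set $R$ is invariant under permutations by definition. Every label appears as $O$ in a vertex of type I with $p=\star$, because the colours on the other three corners can be chosen to give any symbols. Therefore Lemma \ref{coding} applies, and we fix the resulting ${\mathcal A},\sigma,\lambda,\phi$.

\section{Calculation of Convex Polygon}
\label{polygon}

A {\em side letter} consists of a class, a colour and an arrow, together with a {\em sign} $\pm$ if the class is $5$ or $6$. The class and the sign give eight possible {\em sizes} $1,2,3,4,5^\pm,6^\pm$. We let $\sigma$ act on side letters by reversing the sign, if there is one.

A {\em string} is an alternating sequence of side letters and elements of ${\mathcal A}$, starting and ending with side letters, such that $\lambda(\alpha)$ is the label read from the two side letters next to $\alpha$. We regard the elements of ${\mathcal A}$ as the corners of the string. The image of a string under $\sigma$ is again a string.

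We fix one {\em foot string}
\[
s_5,\;\kappa_5,\;5^+,\;\theta,\;6^+,\;\kappa_6,\;s_6.
\]
Here $s_5,s_6$ are ordinary side letters, and the two sides at the foot $\theta$ have colour $0$ and arrows pointing away from $\theta$.

We list the foot string, and all the strings that have at most six corners and no foot. We arrange the listed strings in a cycle, and join each to the next by a corner, an ordinary side, and another corner. This is possible because there are four ordinary classes, and $\lambda$ is surjective. We call the inserted sides {\em connecting sides}. Cutting the cycle at one end of a connecting side gives a word $z$. The boundary of our polygon is the cyclic word
\[
w=z\;\sigma(z)\;\sigma^2(z)\cdots\sigma^7(z).
\]
Let $n$ be the number of sides of $w$. We will use the following properties.
\begin{itemize}
\item Shifting $w$ by one of its eight periods applies $\sigma$ to every letter. By $\sigma^4=1$, the two halves of $w$ are equal.
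\item There are exactly eight feet in $w$. The foot in the period $\sigma^h(z)$ is $\sigma^h(\theta)$, and both of its sides have the sign $(-1)^h$.
\end{itemize}

For a positive integer $D$ and a real number $\ell>0$, we give the corner $\alpha$ the angle
\[
\tfrac{1}{2}\pi+\tfrac{\phi(\alpha)}{D}\pi,
\]
and give the eight sizes the lengths $\ell+\log(1+\frac{k}{D})$, $k=1,\dots,8$. We need to choose $D$ and $\ell$ so that the path described by $w$ closes up.

Moving a frame forward by distance $x$, and turning it by angle $y$, are given in $SL_2({\mathbb R})$ by
\[
S(x)=\begin{pmatrix} e^{x/2} & 0\\ 0 & e^{-x/2}\end{pmatrix},\qquad
Q(y)=\begin{pmatrix} \cos\frac{y}{2} & \sin\frac{y}{2}\\ -\sin\frac{y}{2} & \cos\frac{y}{2}\end{pmatrix}.
\]
Let $W_D(\ell)$ be the product of these matrices along one half of $w$, where we turn by the exterior angle at each corner. As $D\to\infty$, the product converges to $(S(\ell)Q(\frac{1}{2}\pi))^{n/2}$, locally uniformly in $\ell$. Near the side length $\ell_0$ of the regular right-angled $n$-gon, the trace of the limit is
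\[
2\cos\tfrac{n\tau}{2},\qquad\text{where }\cos\tau=\tfrac{1}{\sqrt{2}}\cosh\tfrac{\ell}{2}.
\]
We have $\tau=\frac{\pi}{n}$ at $\ell_0$, and $\tau$ is strictly decreasing in $\ell$. Hence the trace changes sign at $\ell_0$. For all large $D$, therefore, the trace of $W_D(\ell)$ vanishes at some $\ell$, and we may take $\ell\to\ell_0$ as $D\to\infty$. For this $\ell$, we have $W_D(\ell)^2=-1$, which means that the path closes up with all the prescribed angles. Its vertices converge to those of the regular $n$-gon. Therefore for large $D$, it bounds a convex polygon with all angles strictly between $\frac{2}{5}\pi$ and $\frac{2}{3}\pi$. By the first part of Lemma \ref{coding}, the polygon is nearly right.

For large $D$, the trace is a nonzero Laurent polynomial in $e^{\ell/2}$ with real algebraic coefficients. Hence $e^\ell$ is algebraic. By trying $D=1,2,\dots$, and testing the roots by exact arithmetic, an algorithm finds $D$ and $\ell$ that give a nearly right convex polygon. This polygon is $P_M$, and the first part of the main theorem follows.

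Next we determine the vertices in any tiling by $P_M$. We fix an identification of each tile with $P_M$. The following argument applies to any nearly right polygon. If a corner lies in the interior of a side of another tile, then the corners at that point add up to $\pi$. By the bounds on the angles, there are exactly two such corners, which is excluded. Hence the tiling is edge-to-edge. By the same bounds, every vertex has degree $4$.

For $P_M$, the angle sum $2\pi$ means that the four values of $\phi$ add up to zero. By Lemma \ref{coding}, there are two cases.

\subsubsection*{Case. The four corners form an orbit}

The four corners have the same label. Glued sides have the same length, and therefore the same class. The two sides in a label have different classes. Hence glued sides have the same colour, and all four edges are blank.

If one corner is a foot, then the four corners are $\theta,\sigma(\theta),\sigma^2(\theta),\sigma^3(\theta)$. Adjacent feet share an edge, and so have the same sign. Then all four have the same sign, a contradiction.

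\subsubsection*{Case. The four labels form a member of $R$}

The eight sides at the vertex have four classes, each appearing twice. Since glued sides have the same class, the actual arrangement is the one in the definition of $R$. Hence the vertex has type I, II or III.

\medskip

We have proved the following.

\begin{lemma}\label{vertex}
Every tiling by $P_M$ is edge-to-edge. Each vertex either has type I, II or III, or has four blank edges and no foot.
\end{lemma}

\section{Tiling by Congruent Convex Polygon}
\label{tiling}

\subsection{From Tiling to Halting}
\label{sound}

Suppose $P_M$ tiles a closed surface. We regard the tiles as finitely many polygons with sides glued in pairs.

By Lemma \ref{vertex}, both ends of an edge that carries a symbol have type I, II or III. A $V$-edge points to its {\em upper end}, which has type I or II. Its other end is the {\em lower end}, where it is the edge $AA'$. By the definition of $p\to q$, the first state in an $H$-symbol never has mode collar. Hence the lower end has type III if the mode is collar, and has type II otherwise.

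Every tile has a foot. By Lemma \ref{vertex}, there is a vertex of type I, II or III. This gives a $V$-edge, and its upper end gives an $H$-edge.

At a vertex of type I or II, one $H$-edge comes in and one goes out. Therefore the $H$-edges form disjoint directed cycles, which we call {\em latitudes}. The {\em row} of a latitude is the cyclic sequence of the following {\em members}: the tile on the leading side of each $H$-edge, and the tile $K$ at each vertex of type I. For the moment, one tile may give several members.

Each member has a {\em left} and a {\em right} $V$-edge, and its own side is leading on the right one. The right edge of a member is the left edge of the next member, and every $V$-edge arises exactly once in this way, at its upper end. By Table \ref{types}, a member has a well defined state, and the states of consecutive members satisfy $p\,|\,q$. In particular, a row has a well defined mode. The {\em word} of the row is the cyclic word formed by its nonempty letters.

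Consider a member with tile $C$ and state $p$, such that the mode is not collar. The lower end of its left edge has type II, with $C$ in the position $A'$. An $H$-edge starts there, with first state $p$ and counter $0$. We follow the latitude until the next vertex of type II. At each vertex of type I on the way, $C$ is in the position $O$. Therefore we move along the boundary of $C$, and the first state remains $p$. We call this path the {\em bottom} of the member.

The bottom cannot run over the left edge, so it passes each corner of $C$ at most once. The counter goes from $0$ to $8$. Hence the bottom passes all eight feet of $C$. Two members with the same tile $C$, and with modes other than collar, would therefore have the same bottom, and the same left edge. We conclude that $C$ gives only one such member.

At the end of the bottom, $C$ is in the position $A$. The edge $AA'$ there is the right edge of a member with tile $C$ and state $p$. By the uniqueness just proved, this is the member we started with. Thus the bottom runs from the left edge to the right edge of the member.

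Now let $\rho$ be a row whose mode is not collar. The bottoms of its members join, in order, to form one latitude. Let $\rho^+$ be the row of this latitude. Each bottom has at least nine edges and eight vertices of type I. Therefore the numbers of members satisfy
\begin{equation}\label{grow}
|\rho^+|\ge 17|\rho|.
\end{equation}
By the conditions on the roles, the members of $\rho^+$ along one bottom are first, middle, \dots, middle, last. If the word of $\rho$ is nonempty, then its signals are the true neighbouring letters. By the definition of $p\to q$, the word of $\rho^+$ is then obtained from the word of $\rho$ by the substitution in \eqref{step}.

If a latitude has a vertex of type II, then its row is $\rho^+$, where $\rho$ is the row at the upper end of the edge $AA'$. By \eqref{grow}, passing from $\rho^+$ to $\rho$ cannot go on forever. Hence some latitude has only vertices of type I. This latitude is the whole boundary of one tile, and the first state $p$ is the same on all its edges. If $p\ne\star$, then the counter increases by $8$ around a cycle, a contradiction. Hence $p=\star$. The row $\rho_0$ of this latitude has mode run, and has the word $(\#a_0)^n=(\#C_0)^n$.

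Let $\rho_{t+1}=\rho_t^+$, as long as $\rho_t$ has mode run. By \eqref{step}, the word of $\rho_t$ is $(\#C_t)^n$. By \eqref{grow} and the finiteness of the tiling, some $\rho_t$ has mode halt. By \eqref{halt}, the word $C_t$ begins with $\Diamond$. Therefore $M$ halts, after $T\le t$ steps. The members of $\rho_t$ are distinct tiles, and their number is at least $2n\cdot 17^t>17^T$.

\subsection{From Halting to Tiling}
\label{complete}

Suppose the machine, in the form given in Section \ref{rule}, halts at time $T\ge 1$. We construct a closed surface in three steps.

\subsubsection*{The disk}

We start with one $n$-gon, the {\em source}, and surround it by rows $0,1,\dots,T+1$ of $n$-gons. Each new row has one tile along each boundary edge of the previous disk, and one tile at each boundary vertex that belongs to only one tile. Consecutive tiles in a row share an edge. Then the interior vertices have the shapes I and II in Figure \ref{typefig}. We call the last row the {\em collar}.

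The source gets the state $\star$. The rows $0,\dots,T-1$ get mode run, the row $T$ gets mode halt, and the collar gets mode collar. The tiles in row $0$ are middle. In the later rows, the two end tiles along the outer boundary of each tile of the previous row are first and last, and the others are middle. The letters in row $0$ are $\#$ along the edges and $a_0$ at the vertices of the source. The later letters are determined by $p\to q$, and the signals are the true neighbouring letters. Then the row $t$ has the word $(\#C_t)^n$, and \eqref{halt} holds in row $T$.

To {\em place} a tile is to identify its boundary with $w$. We place the source arbitrarily, and then place one row at a time. The states determine the $V$-symbols. They also determine the $H$-symbols along any placed tile, where the counter is the number of feet of the tile passed so far (and is $0$ along the source). We choose all the arrows on the new sides of $V$- and $H$-edges as in Figure \ref{typefig}. For row $t$, we make the following choices.

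\subsubsection*{Case. Vertex of shape I between the previous disk and row $t$}

The corner $O$ and its two sides are known. The two opposite sides get the same sizes, and the colours that give the required $H$-symbols. For the two $V$-edges, we choose two different ordinary classes not used by $O$, and colours that give the required $V$-symbols. The four labels then form a member of $R$. The third part of Lemma \ref{coding} gives the three new corners, with angle sum $2\pi$ at the vertex.

\subsubsection*{Case. Lower end of a $V$-edge in row $t\le T$}

Only the class and the two colours of this $V$-edge, which is ordinary, have been chosen at the vertex. We give the other three edges the other three ordinary classes. We choose their colours to get the symbols of type II, with counters $8$ and $0$. Lemma \ref{coding} gives all four corners, including the two in row $t+1$. No further choice is needed at this vertex when we come to the next row.

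\subsubsection*{Case. Lower end of a $V$-edge in the collar}

Let the $V$-edge have class $a$, and lie between the tiles $A$ and $A'$. We take an ordinary class $b\ne a$. We build a vertex of type III, in which $F$ is the foot $\theta$, and the edges $A'U$, $UF$, $FA$ have sizes $b,6^+,5^+$. All sides on these three edges have colour $0$, and arrows pointing away from the vertex. Lemma \ref{coding} gives the corners $A,A',U$.

We also prescribe the corners at the far ends of the three blank edges. On the side of $F$, they are $\kappa_5$ and $\kappa_6$, followed by $s_5$ and $s_6$. Across the same two edges, we prescribe $\sigma^2(\kappa_5)$ and $\sigma^2(\kappa_6)$, again followed by $s_5$ and $s_6$. On the edge $A'U$, we choose any suitable corner $\kappa$ for $U$, and choose $\sigma^2(\kappa)$ for $A'$, both followed by the same ordinary side letter. In particular, the corner $U$ is the middle of a string with three corners and no foot, which we call the {\em extra string} of the tile $A$.

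\medskip

After these choices, each tile in row $t$ has a prescribed string. It has three or four corners if $t\le T$, and five or six corners in the collar. Every corner in the string has an ordinary side, so that the string has no foot. Hence it is one of the listed strings, and we place the tile by using its listed occurrence in $z$. For $t\le T$, all eight feet are then at vertices of shape I on the outer boundary of the tile. Therefore the counter indeed reaches $8$, and the construction continues.

We complete each vertex of type III by gluing in the foot string and the extra string of the tile $A$ itself, both taken at their listed occurrences in $z$. Thus each collar tile uses three different listed strings, all in the first period of $w$. One of its feet is now at a completed vertex.

\subsubsection*{The other seven feet}

All the gluings made so far remain valid if we shift every placement by $h$ periods. Indeed, the shift applies $\sigma^h$ to all the letters, and this preserves equal lengths and the angle sum $2\pi$.

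We take eight copies of the source and the rows $0,\dots,T$, with the placements shifted by $h=0,1,\dots,7$ periods. We take only one copy of each collar tile. For each $h$, we perform all the gluings above with the $h$-th copy, using the $h$-th period of each collar tile. Different $h$ use disjoint sets of sides. The result is a compact surface $Y$ tiled by $P_M$, with the following properties.
\begin{itemize}
\item The angle sum at each interior vertex is $2\pi$, and all the feet are at interior vertices.
\item A boundary vertex is either a {\em single point}, formed by one corner, or a {\em double point}, formed by two corners $\alpha,\sigma^2(\alpha)$ at the far end of a blank edge.
\item The two boundary edges at a double point are ordinary. Each of them meets a connecting side at its other end, which is a single point.
\end{itemize}

\subsubsection*{Closing the surface}

Let $Y_0,Y_1,Y_2,Y_3$ be copies of the complex $Y$, with the placements in $Y_k$ shifted by $k$ periods. Consider the three permutations of the indices
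\[
\pi_1=(01)(23),\qquad \pi_2=(03)(12),\qquad \pi_3=(02)(13).
\]
We assign $\pi_3$ to each boundary edge of $Y$ of class $5$ or $6$, and assign $\pi_1$ to each boundary edge at a double point. Two of these edges that meet at a single point never receive the same permutation, because the boundary has no foot, and because of the connecting sides. Each remaining boundary edge has single points at both ends. We assign permutations to these edges one by one, always avoiding the ones already given to the two neighbours.

If the edge $e$ is assigned $\pi_i$, then we glue $e$ in $Y_k$ to $e$ in $Y_{\pi_i(k)}$, matching the corresponding ends. The lengths are equal, since $\sigma$ fixes the ordinary sizes, and $\sigma^2$ fixes all the sizes.

At a single point with corner $\alpha$, the two edges have different permutations. These generate the Klein four group, and the four copies of the corner form one vertex. The corners are the orbit of $\alpha$. At a double point, the copies $Y_k$ and $Y_{\pi_1(k)}$ form one vertex. Since $k$ and $\pi_1(k)$ have different parities, the four corners again form an orbit. By Lemma \ref{coding}, the angle sum is $2\pi$ in both cases.

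All the sides are now glued in pairs, and all the angle sums are $2\pi$. Therefore each connected component of the result is a closed hyperbolic surface tiled by $P_M$. Together with Section \ref{sound}, this proves the second part of the main theorem.

\subsection{Tiling of the Hyperbolic Plane}

Let $M$ be any machine, and let $T\ge 1$ be any integer. We repeat the construction in Section \ref{complete} with the source removed, and with all the letters equal to $\varnothing$ and all the signals equal to $\#$. Then \eqref{halt} holds trivially. The vertices on the boundary of the missing source have no condition to satisfy. There we choose any ordinary classes, different for adjacent sides, and colours that give the required $V$-symbols, and any corners with the resulting labels. All the other steps are unchanged, and we leave the sides along the missing sources unglued.

We get a compact hyperbolic surface $X_T$, possibly disconnected, tiled by more than $17^T$ copies of $P_M$. Its boundary consists of $32n$ edges. Each tile meets at most $2n$ others. Hence for each $d>0$, the number of tiles within distance $d$ of the boundary is bounded independently of $T$.

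Choose an orthonormal frame on $X_T$ uniformly at random. With probability tending to $1$ as $T\to\infty$, its base point has distance more than $d$ from the boundary. In that case, the exponential map pulls the tiling back to the disk of radius $d$ around a fixed frame of ${\mathbb H}^2$. For each $d$, the tilings of this disk form a compact space. By a diagonal argument, a subsequence of the distributions converges for all $d$, to a probability measure on the tilings of ${\mathbb H}^2$ by $P_M$.

An isometry of ${\mathbb H}^2$ acts on the frames of $X_T$ that are far enough from the boundary, and the action preserves volume. The remaining frames have probability tending to $0$. Therefore the limit measure is invariant under all isometries. This proves the third part of the main theorem.

\subsection{Proof of the Corollary}

The first part follows from the undecidability of the halting problem. For the third part, we take $P_M$ for a machine that does not halt.

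For the second part, we showed in Section \ref{polygon} that a tiling by a nearly right polygon is edge-to-edge, with all vertices of degree $4$. Whether a given gluing of $n$-gons is a tiling therefore depends only on which sides have equal length, and which quadruples of angles add up to $2\pi$. For each $n$, there are finitely many such patterns. Hence $G(n)$ is finite.

The corners of $P_M$ split into orbits, so that the angle sum is $\frac{n}{2}\pi$, and the area is $\frac{n-4}{2}\pi$. A tiling of an orientable surface of genus $g$ by $P_M$ therefore has $\frac{8(g-1)}{n-4}$ tiles. If $M$ halts after $T$ steps, then the second part of the main theorem gives
\[
17^T<\frac{8(G(n)-1)}{n-4}.
\]
The number $n$ is computable from $M$. A computable upper bound for $G$ would thus give a computable upper bound for the halting time, which is impossible.

\end{document}
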